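# Sharp regularity of Perron's extremal solutions to the one-phase Bernoulli problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Abedin, Feldman and Stinson showed that Perron's extremal solutions of the one-phase Bernoulli problem are inner variational solutions, and classified their blow-ups in the plane. We prove the optimal partial regularity theorem in every dimension. Outside a closed set of codimension at least seven, the free boundary of a largest subsolution is a $C^{1,\gamma}$ hypersurface, and that of a smallest supersolution is locally the union of at most two such hypersurfaces. The results are local and need only a Hölder coefficient. We also show that Caffarelli's minimal solutions are classical in dimensions $d\le6$; the case $d=2$ was conjectured by Jerison and Kamburov. The main tool is a sheeting estimate for stable solutions that holds in all dimensions.

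## 1. Introduction

Let $U\subset\mathbb R^d$ be open, $d\ge2$, and let $Q\in C^{0,\alpha}_{\rm loc}(U)$ be positive, with $0<\alpha\le1$. For continuous $u\ge0$ write $\Omega=\Omega(u)=\{u>0\}$ and $\Gamma=\Gamma(u)=U\cap\partial\Omega$. We study
$$\Delta u=0\ \text{ in }\Omega,\qquad |\nabla u|=Q\ \text{ on }\Gamma,$$
with energy $J_Q(u;B)=\int_B|\nabla u|^2+Q^2\mathbf 1_{\{u>0\}}$. We use the definitions of [AFS].

- $u$ is a *supersolution* if, whenever a smooth $\varphi$ touches $u$ from below at $x$, either $\Delta\varphi(x)\le0$, or $\varphi(x)=0$ and $|\nabla\varphi(x)|\le Q(x)$.
- $u$ is a *subsolution* if, whenever a smooth $\varphi$ touches $u$ from above in $\overline\Omega$ at $x$, either $\Delta\varphi(x)\ge0$, or $\varphi(x)=0$ and $|\nabla\varphi(x)|\ge Q(x)$. A *solution* is both.
- A supersolution $u$ is a *local smallest supersolution* if $v\ge u$ for every supersolution $v$ that equals $u$ outside a ball $B\Subset U$. *Local largest subsolutions* are defined symmetrically.
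- $u\in H^1_{\rm loc}$ is a *downward* (resp. *upward*) *minimizer* if $J_Q(u;B)\le J_Q(v;B)$ for all balls $B\Subset U$ and all $v\in u+H^1_0(B)$ with $0\le v\le u$ (resp. $v\ge u$).

A point $x\in\Gamma$ is *regular* if, near $x$, the set $\Omega$ is one side of a $C^{1,\gamma}$ graph for some $\gamma>0$, $u\in C^{1,\gamma}(\overline\Omega)$, and $|\nabla u|=Q$ on $\Gamma$. It is *double* if $u=u_1+u_2$ near $x$, where $\Omega(u_1)\cap\Omega(u_2)=\emptyset$ and $x$ is regular for both $u_1$ and $u_2$. All other points of $\Gamma$ are *singular*.

### Previous results

Abedin, Feldman and Stinson [AFS, Theorem 1.1] take $Q$ Lipschitz and $U$ of class $C^2$. They consider the largest subsolution below a smooth strict supersolution, and the smallest supersolution above a smooth strict subsolution $g$ with $g>0$ on $\partial U$. Using a parabolic flow, they prove that these are solutions, inner variational solutions, and one-sided minimizers near $\Gamma$.

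For $d=2$ they deduce that largest subsolutions are classical, and that the blow-ups of smallest supersolutions at non-regular points have the form $Q(x)|z\cdot e|$. Nondegeneracy of largest subsolutions was known only for $d=2$ [OE]. For $d\geq3$, the theory of Kriventsov and Weiss [KrW] for inner variational solutions gives rectifiability of $\Gamma$ and regularity of the reduced boundary.

Caffarelli [C] constructed minimal solutions from a restricted class of supersolutions, and proved regularity outside an $\mathcal H^{d-1}$-null set. Jerison and Kamburov conjectured that these solutions are classical when $d=2$ ([JK]; see [AFS, Remark 1.3]).

For energy minimizers the singular set has codimension at least seven [OAI], and this is sharp [DJ]. Stable solutions that are *assumed to be classical* are nondegenerate [KaW], and satisfy curvature estimates for $d\le6$ [CFFS, FRS, LZ]. These results do not apply directly to Perron's solutions, which need be neither minimizing nor classical.

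### New results

**Theorem A.** *Let $u$ be a local smallest supersolution (resp. local largest subsolution) in $U$.*

**(a)** *$u$ is a locally Lipschitz solution and a downward (resp. upward) minimizer. The set $\Omega$ has locally finite perimeter, and*
$$\operatorname{div}\big(2\nabla u\otimes\nabla u-|\nabla u|^2I\big)=Q^2D\mathbf 1_\Omega.\tag{1}$$

**(b)** *The singular set is closed in $U$. It is empty if $d\le6$, locally finite if $d=7$, and of Hausdorff dimension at most $d-7$ if $d\geq 8$.*

**(c)** *A local largest subsolution has no double points. For $x\in\Gamma$ and all small $r$, locally uniformly in $x$, it satisfies*
$$\sup_{B_r(x)}u\ge cQ(x)r,\qquad c\le\frac{|\Omega\cap B_r(x)|}{|B_r|}\le1-c,\qquad c=c(d,\alpha)>0.$$

**(d)** *For every $d\ge7$, the bound in (b) is attained in both classes.*

For Lipschitz $Q$, (1) is the inner variation identity. So (a) extends the main theorem of [AFS] to local extremal solutions and Hölder coefficients, with an elliptic proof. Parts (b) and (c) are new for all $d\ge3$. The two-sheet structure in (b) is new even for $d=2$. Double points do occur [AFS, Figure 1].

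Now let $U$ be a bounded Lipschitz domain. A *strict minorant* is a nonnegative subharmonic $\underline u\in C(\overline U)$ with the following property: each $y\in\Gamma(\underline u)$ lies on the boundary of a ball in $\Omega(\underline u)$, with inner normal $\nu$, and $\liminf_{t\downarrow0}\underline u(y+t\nu)/t>Q(y)$. An example is $g_+$ for any smooth strict subsolution $g$, with no sign condition on $\partial U$.

Let $\mathcal S$ be the class of supersolutions $w\in C(\overline U)$ with $w\ge\underline u$. Caffarelli's class $\mathcal F$, as formulated in [CS, Chapter 6], consists of the $w\in C(\overline U)$ with $w\ge\underline u$ that are superharmonic in $\Omega(w)$ and satisfy one of the following at each $y\in\Gamma(w)$:

- $w(y+z)=o(|z|)$;
- $w$ vanishes on a ball touching $y$, with outer normal $\nu$, and $w(y+z)\le a(z\cdot\nu)_++o(|z|)$ for some $a<Q(y)$.

**Theorem B.**

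**(a)** *Theorem A applies near the free boundary of $\inf\mathcal S$, and near that of the largest subsolution of [AFS].*

**(b)** *Caffarelli's minimal solution $\inf\mathcal F$ satisfies (1) and Theorem A(b), and has no double points. In particular it is classical if $d\le6$.*

**(c)** *Let $u_\lambda$ be $\inf\mathcal S$ for the coefficient $\lambda Q$. For all but countably many $\lambda\in(0,1]$, $u_\lambda$ has no double points.*

Both theorems rest on an estimate for stable solutions. When $Q\equiv1$, put $\nu=\nabla u$ and $H=-u_{\nu\nu}$ at regular points. The *stability inequality* is
$$\int_\Gamma H\phi^2\,d\mathcal H^{d-1}\le\int_\Omega|\nabla\phi|^2.\tag{2}$$

**Theorem C.** *Let $Q\equiv1$, and let $u\ge0$ be $L$-Lipschitz in $B_1$ and harmonic in $\Omega$. Let $Z\subset\Gamma$ be relatively closed with $\mathcal H^{d-2}(Z)=0$. Suppose that all points of $\Gamma\setminus Z$ are regular, and that (2) holds for Lipschitz $\phi$ with compact support in $B_1\setminus Z$. If $P=\{0\}$ or $P=\{e,-e\}$ with $|e|=1$, then*
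$$\sup_{\Omega\cap B_{1/2}}\operatorname{dist}(\nabla u,P)\le C(d,L)\,\|\operatorname{dist}(\nabla u,P)\|_{L^2(\Omega\cap B_1)}.$$

The case $P=\{\pm e\}$ excludes necks between the two sides of a solution close to $|x\cdot e|$, in every dimension. In [CFFS, FRS, LZ], necks are excluded for entire classical solutions with $d\le6$ by a multiscale analysis.

The proof of Theorem C is modelled on Schoen's inequality for stable minimal hypersurfaces [SS] and on Bellettini's use of De Giorgi iteration [B]. The new ingredient is the test function in Lemma 3.1. We take the obstacle argument in Proposition 4.3 from [AFS]. The use of pairs $(u,\chi)$ and of the set of highest density follows [KrW].

## 2. Tools

At a free boundary point where $\nabla\varphi\ne0$, the alternative involving $\Delta\varphi$ can be dropped from both viscosity definitions: test with $(1\mp\delta)\varphi\pm M\varphi^2$. We use the following known results.

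**(T1)** [CS, Lemma 11.19] A supersolution in $B_{2r}(x)$ that is harmonic in $\Omega$ satisfies $|\nabla u|\le C(d)(\sup Q+u(x)/r)$ in $B_r(x)$. Also, supersolutions are preserved under locally uniform convergence of $u$ and $Q$.

**(T2)** [CS, Lemma 11.17] Let $u\ge0$ be Lipschitz and harmonic in $\Omega$. Let $B$ be a ball, $y\in\partial B$, and $u(y)=0$.

1. If $B\subset\Omega$, with inner normal $\nu$ at $y$, then $u(y+z)=a\,z\cdot\nu+o(|z|)$ on $\{z\cdot\nu\ge0\}$, with $a>0$.
2. If $u=0$ in $B$, with outer normal $\nu$ at $y$, then $u(y+z)=a(z\cdot\nu)_++o(|z|)$, with $a\ge0$.

In case 1, $a\le Q(y)$ if $u$ is a supersolution. In case 2, $a\ge Q(y)$ if $u$ is a subsolution and $y\in\Gamma$. To see this, take $\nu=e_d$ and $\psi=|z'|^2-dz_d^2$, so that $\Delta\psi=-2$. For $0<b<a$, small $\kappa>0$ and then small $r$, the maximum principle in $B_1$ shows that $b(z_d-\kappa\psi)$ touches $u(y+rz)/r$ from below at $0$. In case 2, use $b(z_d+\kappa\psi)$ with $b>a$ from above.

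**(T3)** [V, Lemma 4.4] A downward minimizer satisfies $\sup_{B_r(x)}u\ge c(d)\,r\inf_{B_r(x)} Q$ for $x\in\overline\Omega$ and $B_r(x)\Subset U$.

**(T4)** [DS] There are $\bar\varepsilon,\gamma,C>0$, depending on $d$ and $\alpha$, with the following property. Let $u$ be a solution in $B_1$ with $\|Q-1\|_{C^{0,\alpha}}\le\bar\varepsilon$ and $(x_d-\bar\varepsilon)_+\le u\le(x_d+\bar\varepsilon)_+$. Then in $B_{1/2}$ the set $\Omega$ is an epigraph and all free boundary points are regular. The $C^{1,\gamma}$ norms of the graph and of $u|_{\overline\Omega}$ are at most $C$. For constant $Q$, both are smooth [KN].

**(T5)** Let $2\le n\le6$ and $Q\equiv1$. Let $w\not\equiv0$ be a one-homogeneous solution in $\mathbb R^n$ that is regular and satisfies (2) away from the origin. Then $w=(x\cdot e)_+$.

Statement (T5) is elementary for $n=2$. It is due to [CJK] for $n=3$, to [JS] for $n=4$, and to [OAI] for $n=5,6$. The theorem in the preprint [OAI] is stated for minimizers; its proof gives the stable version, as recorded in [FR, Theorem 3]. We use (T5) only in Proposition 5.4. With [JS] alone, our regularity statements hold with critical dimension $5$ in place of $7$.

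The next two lemmas are standard; compare [AFS, §6.3].

**Lemma 2.1.** *Let $w\ge0$ be continuous and $H^1$ near $x_0$. Suppose the supersolution (resp. subsolution) condition fails at $x_0$. Then there is $v\ge w$ (resp. $0\le v\le w$) with strictly smaller energy. It can be taken arbitrarily uniformly close to $w$, and equal to $w$ outside an arbitrarily small ball about $x_0$.*

*Proof.* Let $\varphi$ violate the condition. We may assume that it touches strictly. Let $\delta>0$ be small.

In the first case put $\psi=\varphi+\delta$, $v=\max(w,\psi)$ near $x_0$, and $z=v-w$. Then
$$J_Q(w)-J_Q(v)=\int\big(|\nabla z|^2+2z\Delta\psi\big)-\int_{\{z>0,\,w=0\}}Q^2>0,$$
because $|\nabla z|=|\nabla\psi|>Q$ a.e. on the last set.

In the second case put $\psi=\varphi-\delta$, $v=\min(w,\psi_+)$ near $x_0$, and $z=w-v\not\equiv0$. On $\{w>\psi>0\}$ we have $|\nabla w|^2-|\nabla\psi|^2\ge2\nabla\psi\cdot\nabla z$. On $\{w>0\ge\psi\}$ we have $|\nabla w|^2+Q^2\ge2\nabla\psi\cdot\nabla z$. Hence $J_Q(w)-J_Q(v)\ge-2\int z\Delta\psi>0$. ∎

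In particular, upward minimizers are supersolutions and downward minimizers are subsolutions.

**Lemma 2.2.** *Let $0\le b\le\psi$ be Lipschitz on a closed ball $\overline B$. Then $J_Q$ has a minimizer in $\{w\in b+H_0^1(B):0\le w\le\psi\}$. Every minimizer is continuous on $\overline B$, is a downward minimizer in $B$, and is a supersolution in $\{w<\psi\}$. It is a supersolution in $B$ if $\psi$ is.*

*Proof.* Existence follows from the direct method. For $v\in b+H^1_0(B)$, comparison with $\min(v_+,\psi)$ gives
$$\int_{\{v\ne w\}}|\nabla w|^2\le\int_{\{v\ne w\}}(|\nabla v|^2+C).$$
So $w$ is a quasi-minimizer, and is continuous on $\overline B$ by [G, Theorems 7.6 and 7.8]. Downward minimality is clear. Where $w<\psi$, apply Lemma 2.1. Where $w=\psi$, a function touching $w$ from below also touches $\psi$. ∎

## 3. Proof of Theorem C

Take $e=e_d$. Write
$$p=\nabla u=(p',p_d),\qquad A=D^2u,\qquad\sigma=1-|p|^2,\qquad\beta=\frac1{25d}.$$
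Define $f=|p|$ if $P=\{0\}$, and
$$f=\big(|p'|^2+\beta\sigma^2\big)^{1/2}\quad\text{if }P=\{\pm e_d\}.$$
In both cases $f$ is comparable to $\operatorname{dist}(p,P)$ for $|p|\le L$.

**Lemma 3.1.** *In $\Omega\cap\{f>0\}$ we have $f\Delta f\ge c_0|A|^2$, where $c_0=\beta/10$.*

*Proof.* If $f=|p|$, then $f\Delta f=|A|^2-|Ap|^2/|p|^2\ge|A|^2/d$, since $A$ is trace-free.

In the other case $f=|V|$ with $V=(p',\sqrt\beta\,\sigma)$, so
$$f\Delta f=|DV|^2-|\nabla f|^2+V\cdot\Delta V.$$
We have $\nabla\sigma=-2Ap$ and $\Delta\sigma=-2|A|^2$. At a given point, rotate the first $d-1$ coordinates so that $p'=se_1$. The vectors $e_2,\dots,e_{d-1}$ and $(\sqrt\beta\sigma e_1,-s)/f$ form an orthonormal basis of $V^\perp$. With $M=\sum_{1<i<d}|Ae_i|^2$, we obtain
$$f\Delta f=M+\frac{\beta}{f^2}|A(\sigma e_1+2sp)|^2-2\beta\sigma|A|^2.$$
Now $|\sigma e_1+2sp|^2=\sigma^2+4s^2$. Thus, for a unit vector $b\in\operatorname{span}(e_1,e_d)$,
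$$f\Delta f=M+\beta R|Ab|^2-2\beta\sigma|A|^2,\qquad R=4+\frac{(1-4\beta)\sigma^2}{s^2+\beta\sigma^2}.$$

If $\sigma>0$, then $s^2+\beta\sigma^2\le|p|^2+\sigma=1$. So in all cases $R\ge R_0:=4+\sigma_+^2/2$. Since $\sigma\le1$, we also have $4\le R_0\le\frac92$ and $2\sigma\le\frac49R_0$.

Let $n$ be a unit vector in $\operatorname{span}(e_1,e_d)$ orthogonal to $b$. From $A_{nn}=-A_{bb}-\sum_{1<i<d}A_{ii}$ we get
$$A_{nn}^2\le\tfrac98A_{bb}^2+9(d-2)\sum_{1<i<d}A_{ii}^2.$$
Hence $|An|^2\le\frac98|Ab|^2+9(d-2)M$, and
$$|A|^2=|Ab|^2+|An|^2+M\le\tfrac{17}8\big(|Ab|^2+5dM\big).$$
As $5d\beta R_0\le1$, we conclude that
$$f\Delta f\ge\big(\tfrac8{17}-\tfrac49\big)\beta R_0|A|^2\ge\tfrac{16}{153}\beta|A|^2.\qquad∎$$

**Boundary condition.** Differentiating $|\nabla u|^2=1$ along $\Gamma\setminus Z$ gives $\partial_\nu p=-Hp$. Put $h=(1+|p|^2)/2$, so that $\Delta h=|A|^2$. Since $\sigma=0$ on $\Gamma\setminus Z$, we have there
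$$\partial_\nu h=-Hh,\qquad \partial_\nu f=-Hf\quad\text{where }f>0.\tag{3}$$

**Caccioppoli inequality.** Fix $k_0=k_0(d,L)>0$ with $k_0\sup f\le c_0/2$. For $0<k\le k_0$ set $z_k=(f-kh)_+$. On its support $f\ge k/2$, and Lemma 3.1 gives $\Delta(f-kh)\ge c_0|A|^2/(2f)$.

Let $\eta$ be Lipschitz with compact support in $B_1\setminus Z$. Integration by parts and (3) give
$$\int_\Omega|\nabla(z_k\eta)|^2-\int_\Gamma Hz_k^2\eta^2=\int_\Omega z_k^2|\nabla\eta|^2-\int_\Omega z_k\eta^2\Delta(f-kh).$$
By (2),
$$\int_\Omega\frac{z_k}{f}|A|^2\eta^2\le C\int_\Omega z_k^2|\nabla\eta|^2.$$
Let $k<l\le k_0$. On $\{z_l>0\}$ we have $z_k/f\ge1-k/l$ and $|\nabla z_l|\le C|A|$. Therefore
$$\int_\Omega|\nabla(z_l\eta)|^2\le\frac{Cl}{l-k}\int_\Omega z_k^2|\nabla\eta|^2.\tag{4}$$

**Sobolev inequality.** For Lipschitz $\phi\ge0$ with compact support in $B_1\setminus Z$,
$$\int_\Gamma\phi=-\int_\Omega\nabla u\cdot\nabla\phi\le L\int_\Omega|\nabla\phi|.$$
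The $BV$ Sobolev inequality for $\phi\mathbf 1_\Omega$ then gives $\|\phi\|_{L^{d/(d-1)}(\Omega)}\le C\int_\Omega|\nabla\phi|$. Take $\phi=(z_l\eta)^2$, and use Hölder's inequality and (4):
$$\int_\Omega z_l^2\eta^2\le\frac{Cl}{l-k}\,\big|\Omega\cap\{z_l\eta\ne0\}\big|^{2/d}\int_\Omega z_k^2|\nabla\eta|^2.\tag{5}$$
The set $Z$ has zero capacity and $z_k$ is bounded. So (5) holds for all $\eta\in C_c^1(B_1)$.

**Iteration.** For $0<\kappa\le k_0$ and $j\ge0$ put
$$\kappa_j=\kappa(1-2^{-j-1}),\qquad r_j=\tfrac12+2^{-j-1},\qquad Y_j=\kappa^{-2}\int_{\Omega\cap B_{r_j}}z_{\kappa_j}^2.$$
Since $z_k\ge(l-k)/2$ on $\{z_l>0\}$, (5) gives $Y_{j+1}\le C\,32^jY_j^{1+2/d}$. Hence $Y_j\to0$ if $Y_0\le\delta^2$, where $\delta=\delta(d,L)>0$.

We may assume $f\not\equiv0$. Take $\kappa=\|f\|_{L^2(\Omega\cap B_1)}/\delta$. If $\kappa\le k_0$, we obtain $f\le\kappa h\le C\kappa$ in $\Omega\cap B_{1/2}$. If $\kappa>k_0$, the bound $f\le C\kappa$ is trivial. ∎

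## 4. Two compact classes

If $u\ge0$ is $L$-Lipschitz and harmonic in $\Omega$, then $\mu=\Delta u$ is a nonnegative measure supported on $\Gamma$, and
$$\mu(B_r(x))\le Cr^{d-2}\operatorname{osc}_{B_{2r}(x)}u\le CLr^{d-1}.\tag{6}$$

**Definition 4.1.** A *pair* $(u,\chi)$ consists of a locally Lipschitz $u\ge0$, harmonic in $\Omega$, and a function $\chi\in BV_{\rm loc}(U;\{0,1\})$ with
$$\chi=1\text{ a.e. in }\Omega,\qquad Q|D\chi|\le\mu.\tag{7}$$
It is a *lower pair* if $\chi=\mathbf 1_\Omega$ and $u$ is a supersolution and a downward minimizer. It is an *upper pair* if, for all balls $B\Subset U$ and all $0\le\phi\in H_0^1(B)$,
$$\int_B|\nabla u|^2\le\int_B|\nabla(u+\phi)|^2+Q^2(1-\chi)\mathbf 1_{\{\phi>0\}}.\tag{8}$$

Inequality (8) implies upward minimality. So in both classes $u$ is a supersolution.

**Lemma 4.2.** *If $u$ is a locally Lipschitz subsolution that is harmonic in $\Omega$, then $(u,\mathbf 1_{\overline\Omega})$ is a pair.*

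*Proof.* Work in a relatively compact open subset of $U$. The function $u^t(x)=\max_{\overline B_t(x)}u$ is Lipschitz and subharmonic. Its positivity set is $E_t=\{\operatorname{dist}(\cdot,\Omega)<t\}$.

Let $x\in\partial E_t$, and let $y\in\Gamma$ be a nearest point. Then $u$ vanishes in $B_t(x)$, so (T2) gives
$$u^t(x+z)\ge u(y+z)\ge Q(y)(z\cdot\nu)_++o(|z|).$$
Since $u^t(x)=0$, the mean of $u^t$ on $\partial B_r(x)$ equals $|\partial B_1|^{-1}\int_0^rs^{1-d}\Delta u^t(B_s(x))\,ds$. Compare this with the same identity for $(z\cdot\nu)_+$. It follows that the upper $(d-1)$-density of $\Delta u^t$ at $x$ is at least $Q(y)\geq(1-Ct^\alpha)Q(x)$.

By [AFP, Theorem 2.56 and Proposition 3.62],
$$\Delta u^t\ge(1-Ct^\alpha)\,Q\,\mathcal H^{d-1}|_{\partial E_t}\ge(1-Ct^\alpha)\,Q\,|D\mathbf 1_{E_t}|.$$
Let $t\to0$ and use lower semicontinuity. ∎

**Proposition 4.3.**

1. *If $u$ is a supersolution and a downward minimizer, then $(u,\mathbf 1_\Omega)$ is a lower pair. This applies to local smallest supersolutions.*
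2. *If $u$ is a local largest subsolution, then $(u,\mathbf 1_{\overline\Omega})$ is an upper pair.*

*Proof.* 1. By Lemma 2.1, $u$ is a solution, so it is locally Lipschitz by (T1). Together with (T3), this shows that $\Gamma$ is porous, and hence $|\Gamma|=0$. Now apply Lemma 4.2.

A local smallest supersolution is harmonic in $\Omega$, by harmonic replacement in small balls. Hence it is locally Lipschitz. Let $w$ be given by Lemma 2.2 with $b=\psi=u$, and extend it by $u$ outside $B$. The proof of that lemma shows that $w$ is a supersolution in $U$. Thus $w=u$, which is downward minimality.

2\. Again $u$ is harmonic in $\Omega$. So it is subharmonic and belongs to $H^1_{\rm loc}$. Let $w$ minimize
$$I(w)=\int_B|\nabla w|^2+Q^2\mathbf 1_{\{w>0\}\setminus\overline\Omega}$$
among $w\in u+H_0^1(B)$ with $w\ge u$. Extend $w$ by $u$.

The harmonic replacement $h$ of $w$ in any ball $B'\subset B$ is admissible, so $\int_{B'}|\nabla(w-h)|^2\le C|B'|$. By Morrey's argument, $w$ is continuous in $B$. If $h_B$ is the harmonic extension of $u|_{\partial B}$, comparison with $\min(w,h_B)$ gives $u\le w\le h_B$. Hence $w\in C(U)$.

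We check that $w$ is a subsolution at each $x_0\in\overline{\Omega(w)}$. If $x_0\in\overline\Omega$ and $w(x_0)=u(x_0)$, a test function for $w$ is also one for $u$. Otherwise $w(x_0)>u(x_0)$, or $u=0$ near $x_0$. In both cases the downward perturbations of Lemma 2.1 are admissible and change $I$ and $J_Q$ by the same amount. So the condition cannot fail at $x_0$.

Extremality now gives $w=u$, which is (8). Thus $u$ is a supersolution and is locally Lipschitz, and Lemma 4.2 applies. ∎

**Splitting.** Let $(u,\mathbf 1_\Omega)$ be a lower pair, and let $\Omega'$ be a union of components of $\Omega$. Then $u'=u\mathbf 1_{\Omega'}$ also gives a lower pair. Indeed, a downward competitor $v$ for $u'$ gives the competitor $v+u-u'$ for $u$. Also $u'\le u$, and $u'$ vanishes near every point where $u'<u$, so $u'$ is a supersolution.

From now on all pairs are upper or lower.

**Lemma 4.4 (compactness).** *Let $(u_k,\chi_k)$ be pairs of the same type in a connected open set, with $u_k$ bounded at one point. Suppose that their coefficients $Q_k$ are locally bounded in $C^{0,\alpha}$ and converge to $Q>0$. Then, along a subsequence, $u_k\to u$ locally uniformly and in $H^1_{\rm loc}$, and $\chi_k\to\chi$ in $L^1_{\rm loc}$. The limit is a pair of the same type.*

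*Proof.* By (T1), (6) and (7), a subsequence converges locally in $C^0\times L^1$, and (7) passes to the limit. For a cutoff $\eta$,
$$\int\eta|\nabla(u_k-u)|^2=-\int\eta(u_k-u)\,d(\mu_k-\mu)-\int(u_k-u)\nabla\eta\cdot\nabla(u_k-u)\to0.$$
So (8) passes to the limit for each fixed $\phi$.

For lower pairs, (T3) shows that $u_k$ eventually vanishes on each compact set disjoint from $\overline{\Omega(u)}$. The estimate (T3) also passes to $u$, so $|\Gamma(u)|=0$. Hence $\chi=\mathbf 1_{\Omega(u)}$.

Let $v$ be a downward competitor for $u$ in $B$, extended by $u$. Let $\eta\geq0$ be a cutoff equal to $1$ on $B$ and supported in a slightly larger ball $B'$. Put
$$v_k=\big(u_k-u+v-\|u_k-u\|_{L^\infty(B')}\,\eta\big)_+.$$
This is a downward competitor for $u_k$ in $B'$, and $v_k\le v$ in $B$. Therefore
$$J_Q(u;B')=\lim J_{Q_k}(u_k;B')\le\limsup J_{Q_k}(v_k;B')\le J_Q(v;B').\qquad∎$$

Convergence of pairs always has this meaning. If $u(x)=0$, a *blow-up* at $x$ is a limit of $(u(x+r\,\cdot)/r,\ \chi(x+r\,\cdot))$ along a sequence $r\to0$. It is a pair in $\mathbb R^d$ with constant coefficient $Q(x)$. We often divide $u$ and $Q$ by this constant.

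**Lemma 4.5.** *Let $(u,\chi)$ be a pair with $|\nabla u|\le L$.*

1. *If $x\in\overline\Omega$ and $B_r(x)\Subset U$, then $\int_{B_r(x)}\chi\ge cr^d$, where $c>0$ depends on $d$ and $L/\inf_{B_r(x)} Q$.*
2. *If the pair is upper and $\chi\equiv1$, then $u$ is harmonic.*
3. *Let $Q\equiv1$ and $u=a(x_d)_++b(-x_d)_+$ in $\mathbb R^d$, with $a>0$. Then $(u,\chi)$ is the half-plane pair $((x_d)_+,\mathbf 1_{\{x_d>0\}})$, or it is lower and equals $(|x_d|,1)$.*
4. *If $y\in\Gamma$ lies on the boundary of a ball in $\Omega$, then some normalized blow-up at $y$ is a rotation of a pair in part 3. Such points are dense in $\Gamma$.*

*Proof.* 1. Put $V(r)=\int_{B_r(x)}\chi>0$. For a.e. $r$ we have $\mu(B_r)\le\int_{\partial B_r}|\nabla u|\le LV'(r)$. The isoperimetric inequality and (7) give $V^{1-1/d}\le CV'$. Integrate.

2\. Replace $\phi$ by $t\phi$ in (8) and let $t\downarrow0$.

3\. The supersolution property gives $a,b\le1$. For a lower pair, splitting shows that both summands are subsolutions. So $a=1$ and $b\in\{0,1\}$. For an upper pair, $\chi$ is constant on $\{x_d<0\}$ by (7), and the constant is $0$ by part 2. Hence $b=0$, and (7) gives $a\ge1$.

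4\. By (T2), after a rotation, a blow-up $u_0$ equals $az_d$ on $\{z_d\ge0\}$ with $a>0$. Apply (T2) to $u_0\mathbf 1_{\{z_d<0\}}$. It shows that a blow-up of $u_0$ at $0$ has the form in part 3. By a diagonal argument, this is also a blow-up of $u$ at $y$. For density, take nearest free boundary points to points of $\Omega$. ∎

## 5. Stationarity and dimension reduction

Write $T(u)=2\nabla u\otimes\nabla u-|\nabla u|^2I$.

**Proposition 5.1.** *Every upper or lower pair satisfies $\operatorname{div}T(u)=Q^2D\chi$.*

*Proof.* For $x\in\Gamma$ put $m(x)=\limsup_{r\to0}r^{-1}\sup_{B_r(x)}u$. Let $u_\varepsilon=u*\rho_\varepsilon$, with a radial mollifier. Since $\operatorname{div}T(u_\varepsilon)=2\Delta u_\varepsilon\nabla u_\varepsilon$,
$$\langle\operatorname{div}T(u_\varepsilon),\xi\rangle=2\int(\xi\cdot\nabla u_\varepsilon)*\rho_\varepsilon\,d\mu.$$
On $B_\varepsilon(x)$ we have $|\nabla u_\varepsilon|\le C\varepsilon^{-1}\sup_{B_{2\varepsilon}(x)}u$. The reverse Fatou lemma shows that $\operatorname{div}T(u)$ is a measure with $|\operatorname{div}T(u)|\le Cm\mu$.

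By (6) and (7), $m>0$ on the reduced boundary of $\{\chi=1\}$. Therefore
$$\operatorname{div}T(u)-Q^2D\chi=F\mu,$$
where $F$ is locally bounded and vanishes on $\{m=0\}$.

Let $x$ be a $\mu$-Lebesgue point of $F$ with $m(x)>0$. Choose a blow-up $(u_0,\chi_0)$ at $x$ with $u_0\not\equiv0$. By (6) and Lemma 4.4,
$$\operatorname{div}T(u_0)-Q(x)^2D\chi_0=F(x)\Delta u_0.$$
This identity persists under further blow-ups at any point of $\Gamma(u_0)$, which is nonempty. By Lemma 4.5(4), it therefore holds for one of the two pairs in Lemma 4.5(3), up to rotation and normalization. For both pairs the left side vanishes and the Laplacian does not. Hence $F(x)=0$. ∎

For $u(x)=0$ define the Weiss energy [W]
$$W(x,r)=\frac1{Q(x)^2|B_r|}\Big(\int_{B_r(x)}\big(|\nabla u|^2+Q(x)^2\chi\big)-\frac1r\int_{\partial B_r(x)}u^2\Big).$$
Test the identity $\operatorname{div}(T(u)-Q(x)^2\chi I)=(Q^2-Q(x)^2)D\chi$ with the radial field on $B_r(x)$. By (6) and (7), the right side contributes $O(r^{d+\alpha})$. Using $\int_{B_r}|\nabla u|^2=\int_{\partial B_r}u\,\partial_ru$, we obtain
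$$\partial_rW(x,r)=\frac2{Q(x)^2|B_r|}\int_{\partial B_r(x)}\Big(\partial_ru-\frac ur\Big)^2+O(r^{\alpha-1}).\tag{9}$$
There is no error term when $Q$ is constant.

Consequently $\Theta(x)=W(x,0+)$ exists. It is upper semicontinuous under simultaneous convergence of points and pairs.

A *cone* is a pair in $\mathbb R^d$ with $Q$ constant and $u$ one-homogeneous. Its $\chi$ is zero-homogeneous: by Proposition 5.1, $\chi(s\,\cdot)-\chi$ is an integer constant, and it depends continuously on $s$. By (9), every blow-up is a cone. For a cone, the two terms of $W(0,r)$ involving $u$ cancel. Hence, for every pair,
$$\Theta(x)=\lim_{r\to0}\frac1{|B_r|}\int_{B_r(x)}\chi\le1.$$
At every zero $y$ of a cone,
$$\Theta(y)\le W(y,r)\le W(y,\infty)=\Theta(0).\tag{10}$$

Define
$$\Sigma=\{x\in\Gamma:\Theta(x)=1\},\qquad S=\{x\in\Gamma\setminus\Sigma:x\text{ is not regular}\}.$$
The set $\Sigma$ is closed in $U$, and $S$ is closed in $U\setminus\Sigma$.

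**Lemma 5.2.**

1. *Suppose that pairs $(u_k,\chi_k)$ converge in $B_1$ to the half-plane pair, with $Q_k\to1$ in $C^{0,\alpha}$. Then, for large $k$, all points of $\Gamma(u_k)\cap B_{1/4}$ are regular. Moreover $|\nabla u_k|\to1$ uniformly on $\Omega(u_k)\cap B_{1/4}$.*
2. *Suppose that $(u_k,\chi_k)\to(u,\chi)$, $\Gamma(u_k)\ni x_k\to x$, and $u$ has a half-plane blow-up at $x$. Then $x_k$ is regular for large $k$.*

*Proof.* We first show that, for any pair, $u$ is a solution in $U\setminus\Sigma$. Let $\varphi$ touch $u$ from above in $\overline\Omega$ at $x\in\Gamma\setminus\Sigma$. A blow-up satisfies $u_0\le(\nabla\varphi(x)\cdot z)_+$. Since $0<\Theta(x)<1$, the function $\chi_0$ is nonconstant, so $u_0\not\equiv0$ by (7). By (T2) and homogeneity, $u_0=a(z\cdot\nu)_+$ with $0<a\le|\nabla\varphi(x)|$. Lemma 4.5(3) gives $a=Q(x)$, as required.

In part 1, upper semicontinuity of $\Theta$ shows that $\Sigma(u_k)\cap B_{3/4}$ is eventually empty. For each $\varepsilon>0$, Lemma 4.5(1) shows that $u_k$ eventually vanishes on $B_{3/4}\cap\{x_d<-\varepsilon\}$. So (T4) applies, and its uniform bounds give the convergence of the gradients.

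For part 2, rescale about $x$ by suitable radii tending slowly to zero, and apply part 1. ∎

**Lemma 5.3.** *Let $(u,\chi)$ be a pair with $Q\equiv1$. Then (2) holds for every Lipschitz $\phi$ that has compact support in a ball $B\Subset U$ and whose support meets $\Gamma$ only in regular points.*

*Proof.* Passing to $|\phi|$ and approximating, we may assume that $\phi\ge0$ is smooth. Near $\overline\Omega\cap\operatorname{spt}\phi$, extend $u|_{\overline\Omega}$ to a smooth $\tilde u$ that is negative off $\overline\Omega$. We may assume that $\phi$ is supported in this neighbourhood.

Put $u_t=\tilde u+t\phi$ and $j(t)=J_1((u_t)_+;B)$. For small $t$,
$$j'(t)=-2\int_{\{u_t>0\}}\phi\,\Delta u_t+\int_{\{u_t=0\}}\frac{1-|\nabla u_t|^2}{|\nabla u_t|}\,\phi.$$
On $\{u_t=0\}$ we have $|\nabla u_t|^2=1+2t(\phi_\nu+H\phi)+O(t^2)$. Thus
$$j'(0)=0,\qquad j''(0)=2\int_\Omega|\nabla\phi|^2-2\int_\Gamma H\phi^2.$$
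One-sided minimality gives $j(t)\ge j(0)$ for one sign of $t$. Hence $j''(0)\ge0$. ∎

**Proposition 5.4.** *For any pair, $S$ is empty if $d\le6$, discrete if $d=7$, and of dimension at most $d-7$ if $d\geq8$.*

*Proof.* We use Federer's argument. Suppose that $(u_k,\chi_k)\to(u,\chi)$, $S(u_k)\ni x_k\to x$, and $\Theta(x)<1$. Lemma 4.5(1) gives $\Theta(x)>0$. So $\chi$ is nonconstant near $x$, and $x\in\Gamma(u)$ by (7). Lemma 5.2 then gives $x\in S(u)$.

By (10), a blow-up at a point of $S$ has $\Theta<1$ at all its zeros. The preceding observation therefore applies to every such blow-up sequence. If $\mathcal H^s(S)>0$, blowing up at a point of positive upper $\mathcal H^s_\infty$-density produces a cone with $\Sigma=\emptyset$, $0\in S$ and $\mathcal H^s(S)>0$.

Let $V\subset S$ be the subspace along which this cone is invariant. If $S\ne V$, blow up at a point of $S\setminus V$, choosing a density point as above if $\dim V<s$. This increases $\dim V$. After finitely many steps, $S=V$ and $\dim V\ge s$.

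The restriction of the final cone to $V^\perp$ is nonzero, is regular away from the origin, and is not a half-plane solution. It is stable, by Lemma 5.3 with long cutoffs in the directions of $V$. Lemma 4.5(3) and (T5) give $\dim V^\perp\ge7$. Hence $s\le d-7$.

If $d=7$ and $x\in S$ were not isolated in $S$, some blow-up at $x$ would contain a ray in its set $S$. This contradicts the bound just proved. ∎

## 6. Points of full density

It remains to understand $\Sigma$. A priori it may have positive $\mathcal H^{d-1}$ measure, so Theorem C cannot be applied across it. We apply Theorem C instead in balls that touch $\Sigma$.

**Lemma 6.1.** *A cone with $Q\equiv1$ and $\Theta(0)=1$ equals $(0,1)$ if it is upper, and $(|x\cdot e|,1)$ with $|e|=1$ if it is lower.*

*Proof.* We have $\chi\equiv1$. In the upper case $u$ is harmonic, nonnegative and zero at $0$, so $u\equiv0$.

In the lower case $u\not\equiv0$, and $\Theta(y)=1$ at every zero $y$. By (9) and (10), $u$ is homogeneous about each zero. So $\{u=0\}$ is a subspace along which $u$ is invariant. It carries the nonzero measure $\mu$, so it is a hyperplane by (6). Apply Lemma 4.5(3). ∎

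**Lemma 6.2.** *Let $Q_k\equiv1$, and let $(u_k,\chi_k)$ converge in $B_1$ to a cone as in Lemma 6.1. Then, uniformly on $\Omega(u_k)\cap B_{1/2}$, we have $|\nabla u_k|\to0$ in the upper case and $|\nabla u_k|\to1$ in the lower case.*

*Proof.* Let $y_k\in\Omega(u_k)\cap B_{1/2}$. It suffices to find the limit of $|\nabla u_k(y_k)|$ along a subsequence. Put
$$r_k=\min\{1/4,\ \operatorname{dist}(y_k,\Sigma(u_k))\}>0.$$
By Lemma 5.3 and Proposition 5.4, Theorem C applies in $B_{r_k}(y_k)$ with $Z=S(u_k)$. If $\inf r_k>0$, the claim follows from strong $H^1$ convergence.

Otherwise we may assume $r_k\to0$. Choose $x_k\in\Sigma(u_k)$ with $|x_k-y_k|=r_k$. For fixed $R$ and large $k$, monotonicity gives
$$1=\Theta_k(x_k)\le W_k(x_k,Rr_k)\le W_k(x_k,1/8).$$
The right side tends to $1$, because the limit cone is homogeneous about each of its zeros and has $\chi\equiv1$.

So the rescalings about $x_k$ by $r_k$ subconverge to a pair with $W(0,\cdot)\equiv1$. This is again a cone as in Lemma 6.1, possibly with a different $e$. Apply Theorem C in the unit ball about $(y_k-x_k)/r_k$, and use strong $H^1$ convergence. ∎

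Write $N(x,r)=|\{\chi=0\}\cap B_r(x)|/|B_r|$.

**Proposition 6.3.** *There is $\varepsilon=\varepsilon(d,\alpha)>0$ such that every upper pair in $B_1$ with $0\in\Gamma$ and $\|Q-1\|_{C^{0,\alpha}}\le\varepsilon$ satisfies $N(0,1)\ge\varepsilon$.*

*Proof.* First let $Q\equiv1$. If the claim fails, there are such pairs with $\chi_k\to1$. By Lemma 4.5(2) they subconverge to $(0,1)$. Lemma 6.2 gives $|\nabla u_k|\le1/2$ in $B_{1/2}$ for large $k$. But $u_k$ has a half-plane blow-up at some point of $B_{1/2}$, by Lemma 4.5(4). So the claim holds for $Q\equiv1$, with a constant $\varepsilon_1<1/2$.

Now suppose that $Q_k\to1$ in $C^{0,\alpha}$ and $N_k(0,1)\to0$. Choose $x_k\in\Gamma(u_k)\cap B_{1/4}$ with a half-plane blow-up, so that $N_k(x_k,0+)=1/2$. Let $r_k$ be the largest $r\le1/2$ with $N_k(x_k,r)\ge\varepsilon_1/2$. Then $r_k\to0$.

Rescaling about $x_k$ by $r_k$ gives, in the limit, an entire upper pair with $Q\equiv1$ and
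$$N(0,1)=\varepsilon_1/2,\qquad N(0,R)\le\varepsilon_1/2\quad\text{for }R\ge1.$$
Its $\chi$ is nonconstant, so it has a free boundary point $z$. The first case gives $N(z,R)\ge\varepsilon_1$ for all $R$. This is a contradiction as $R\to\infty$. ∎

**Proposition 6.4.** *There is $\varepsilon=\varepsilon(d,\alpha)\in(0,1/100)$ with the following property. Let $(u,\mathbf 1_\Omega)$ be a lower pair in $B_1$ with*
$$\|Q-1\|_{C^{0,\alpha}}\le\varepsilon,\qquad\big|u-|x_d|\big|\le\varepsilon.$$
*Then $u=u_1+u_2$ in $B_{1/8}$, where $\Omega(u_1)$ and $\Omega(u_2)$ are disjoint and are the regions above and below two $C^{1,\gamma}$ graphs in $\{|x_d|\le8\varepsilon\}$. All free boundary points of $u_i$ are regular, and $\|u_i\|_{C^{1,\gamma}(\overline{\Omega(u_i)})}\le C(d,\alpha)$.*

*Proof.* **Step 1.** We show that the conclusion holds for small $\varepsilon$ provided that
$$|\nabla u|\ge1/2\quad\text{in }\Omega\cap B_{1/2}.\tag{11}$$
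From $y\in\Omega\cap B_{1/4}$, follow the field $\nabla u/|\nabla u|$ for time $8\varepsilon$. The curve stays in $\Omega\cap B_{1/2}$ and ends at a point $X(y)$ where $u>4\varepsilon$. Hence $X_d(y)\ne0$.

The sign of $X_d(y)$ is therefore locally constant, and it equals the sign of $y_d$ when $|y_d|>8\varepsilon$. It splits $\Omega\cap B_{1/4}$ into disjoint open sets $\Omega_1$ and $\Omega_2$. By splitting, $u_i=u\mathbf 1_{\Omega_i}$ are solutions. We have
$$(x_d-17\varepsilon)_+\le u_1\le(x_d+17\varepsilon)_+,$$
and the reflected bounds hold for $u_2$. Apply (T4).

**Step 2.** Let $Q\equiv1$. Lemmas 4.4 and 6.2 give (11) for small $\varepsilon$. So the proposition holds in this case, with some constant $\varepsilon_0$. Put
$$E(v,r)=\min_{|e|=1}r^{-1}\big\|v-|x\cdot e|\big\|_{L^\infty(B_r)}.$$
Suppose that $v$ gives an entire lower pair with $Q\equiv1$, and that $E(v,R)\le\varepsilon_0$ for all $R\ge1$. Letting $R\to\infty$ in the rescaled $C^{1,\gamma}$ bounds shows that $\nabla v$ is locally constant in $\Omega(v)$. Hence $\Omega(v)$ consists of two disjoint half-spaces, and
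$$v=(x\cdot e-a)_++(b-x\cdot e)_+,\qquad b\le a,\quad |e|=1.\tag{12}$$

**Step 3.** We prove (11) in general. Suppose instead that $Q_k\to1$ in $C^{0,\alpha}$ and $u_k\to|x_d|$ uniformly, while $|\nabla u_k(y_k)|<1/2$ at points $y_k\in\Omega(u_k)\cap B_{1/2}$. Interior estimates force $y_k\cdot e_d\to0$.

The continuous function $r\mapsto E(u_k(y_k+\cdot),r)$ tends to infinity as $r\to0$. It is at most $\delta_k/r$ for $r\le1/2$, where $\delta_k\to0$. Let $r_k$ be the largest $r\le1/2$ at which it equals $\varepsilon_0$. Then $r_k\to0$.

The functions $v_k=u_k(y_k+r_k\,\cdot)/r_k$ subconverge to a function $v$ of the form (12), with $E(v,1)=\varepsilon_0$. So $a$ and $b$ are not both zero. By (T3), $0\in\overline{\Omega(v)}$. Hence either $v(0)>0$, or $v$ is a half-plane solution near $0$. Interior estimates in the first case, and Lemma 5.2 in the second, give $|\nabla v_k(0)|\to1$. This contradicts the choice of $y_k$. ∎

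**Proof of Theorem A(a)–(c).** By Proposition 4.3, $u$ belongs to a lower or an upper pair.

For any lower pair, let $x\in\Sigma$. By Lemma 6.1, Proposition 6.4 applies at a small scale about $x$. Since $\Theta(x)=1$, the point $x$ lies on both graphs, so it is double. Every nearby free boundary point is regular or double. Conversely, double points have $\Theta=1$. So $S$ is the singular set, and it is closed. Propositions 5.1 and 5.4 give (a) and (b).

For a largest subsolution, Proposition 6.3 gives $N(x,r)\ge\varepsilon$ for $x\in\Gamma$ and small $r$. Hence $\Sigma=\emptyset$, and there are no double points. Since $\chi=\mathbf 1_{\overline\Omega}$, the Lebesgue density theorem gives $|\Gamma|=0$. So $\chi=\mathbf 1_\Omega$ a.e., and (a) and (b) follow as before.

The lower volume bound in (c) is Lemma 4.5(1) with (T1). Finally, the relative isoperimetric inequality, (7) and (6) give
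$$cQ(x)r^{d-1}\le\mu(B_{r/2}(x))\le Cr^{d-2}\sup_{B_r(x)}u.\qquad∎$$

## 7. Proof of Theorem B

Put $U_0=U\setminus\overline{\Omega(\underline u)}$.

**Lemma 7.1.** *Let $\mathcal A$ be $\mathcal S$ or $\mathcal F$, and let $u=\inf\mathcal A$. Then $u\in C(\overline U)$ is a locally Lipschitz supersolution, harmonic in $\Omega$, and $\Gamma\subset U_0$. On each closed ball in $U$, it is the uniform limit of functions $w_k\in\mathcal A$ that are Lipschitz there.*

*Proof.* The class $\mathcal A$ consists of supersolutions and is closed under minima. It contains the harmonic extension $h$ of $\underline u|_{\partial U}$. Thus $\underline u\le u\le h$, which gives continuity at $\partial U$.

Fix a ball $B\Subset U$. For $w\in\mathcal A$, define $\tilde w$ by replacing $w$ in $B\cap\Omega(w)$ with the Perron harmonic function having boundary values $w$. Then $\underline u\le\tilde w\le w$. The function $\tilde w$ is continuous: use $0\le\tilde w\le w$ at zeros of $w$, and the regularity of $\partial B$ at the other boundary points. It is superharmonic in $\Omega(w)$, so $\Gamma(\tilde w)\subset\Gamma(w)$ by the strong minimum principle. It inherits the free boundary conditions from $w$. Hence $\tilde w\in\mathcal A$.

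The family $\{\tilde w:w\in\mathcal A,\ w\le h\}$ is directed downward and has infimum $u$. By (T1), it is locally equi-Lipschitz in $B$. So a sequence from it converges to $u$ locally uniformly in $B$.

Finally, $u$ cannot vanish at a point of $\Gamma(\underline u)$, by (T2) and the definition of a strict minorant. Hence $\Gamma\subset U_0$. ∎

**Lemma 7.2.** *Let $x_0$ be a double point of $u$. In a fixed neighbourhood of $x_0$, let $v_k\ge u$ give lower pairs for the coefficients $\lambda_kQ$. If $\lambda_k\to1$ and $v_k\to u$ uniformly, then $v_k(x_0)=0$ for large $k$.*

*Proof.* After a fixed rescaling and rotation about $x_0$, Proposition 6.4 applies to $v_k$ for all large $k$, and $u(te_d)>0$ for $0<|t|\le1/10$. The points $\pm e_d/10$ lie in different components of $\Omega(v_k)\cap B_{1/8}$. So $v_k$ vanishes somewhere on the segment between them, necessarily at $0$. ∎

**Proof of (a).** Let $u=\inf\mathcal S$. A supersolution that equals $u$ outside a ball $B\Subset U_0$ belongs to $\mathcal S$. Hence $u$ is a local smallest supersolution in $U_0$. The largest subsolution of [AFS] is a local largest subsolution near each free boundary point, by [AFS, Lemmas 2.6 and 2.8]. ∎

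**Proof of (b).** Let $u=\inf\mathcal F$, and let $B\Subset U_0$ be a ball. Take $w_k\to u$ on $\overline B$ as in Lemma 7.1.

*Step 1: comparison.* Let $G\Subset B$ be open and $0<\lambda<1$. Let $v$ be a solution for $\lambda Q$ near $\overline G$, with $v>u$ on $\partial G$. We claim that $v\ge u$ in $G$.

Put $v_t(x)=\min_{\overline B_t(x)}v$. This function is Lipschitz, and superharmonic where positive. If $x\in\Gamma(v_t)$, then $B_t(x)\subset\Omega(v)$ and $v(y)=0$ for some $y\in\partial B_t(x)$. So $v_t$ vanishes in $B_t(y)$, and $v_t(x+z)\le v(y+z)$. With $\nu=(x-y)/t$, (T2) gives
$$v_t(x+z)\le\lambda Q(y)(z\cdot\nu)_++o(|z|).$$

For small $t$ we have $\lambda Q(y)<Q(x)$, and $v_t>u$ on $\partial G$. For large $k$, the function equal to $\min(w_k,v_t)$ in $G$ and to $w_k$ elsewhere then belongs to $\mathcal F$. Hence $u\le v_t\le v$ in $G$.

*Step 2: downward minimality.* Let $v^\delta$ be given by Lemma 2.2 for the coefficient $\lambda Q$ and $b=\psi=u+\delta$. It is a solution in $\{v^\delta<u+\delta\}$. Step 1 with $G=\{v^\delta<u+\delta/2\}$ gives $u\le v^\delta\le u+\delta$.

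Let $v$ be a downward competitor for $u$ in $B$. Let $0\le\zeta\le1$ be Lipschitz with $\zeta=1$ on $\partial B$. Then $v+\delta\zeta$ competes with $v^\delta$. By lower semicontinuity,
$$J_{\lambda Q}(u;B)\le\liminf_{\delta\to0}J_{\lambda Q}(v^\delta;B)\le J_{\lambda Q}(v;B)+\int_{B\cap\{\zeta>0\}}Q^2.$$
Shrink the support of $\zeta$ and let $\lambda\uparrow1$. Thus $u$ is a downward minimizer, and it gives a lower pair in $U_0$. We proved (1) and Theorem A(b) for all lower pairs.

*Step 3: no double points.* Suppose that $x_0\in B$ is a double point. Then
$$w_k(x_0+z)\ge Q(x_0)|z\cdot e|+o(|z|),$$
so the definition of $\mathcal F$ forces $w_k(x_0)>0$.

Let $v_k$ be given by Lemma 2.2 with $b=u$ and $\psi=w_k$. We have
$$J_Q(\max(v_k,u))+J_Q(\min(v_k,u))=J_Q(v_k)+J_Q(u).$$
By Step 2, $\max(v_k,u)$ is also a minimizer. So we may assume $u\le v_k\le w_k$. Each $v_k$ gives a lower pair in $B$, and Lemma 7.2 shows that $v_k(x_0)=0$ for large $k$.

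But then $v_k(x_0)<w_k(x_0)$, so $v_k$ is an unconstrained minimizer in a small ball about $x_0$. By [AC, Lemma 3.7], its zero set has positive lower density at $x_0$. This contradicts $v_k\ge u$. ∎

**Proof of (c).** The function $u_\lambda$ is nonincreasing in $\lambda$. So $\lambda\mapsto\int_Uu_\lambda$ is continuous outside a countable set. At a continuity point $\lambda$, (T1) shows that $u_{\lambda'}\downarrow u_\lambda$ locally uniformly as $\lambda'\uparrow\lambda$.

If $u_\lambda$ had a double point $x_0$, Lemma 7.2 would give $u_{\lambda'}(x_0)=0$ for some $\lambda'<\lambda$. A blow-up of $u_{\lambda'}$ at $x_0$ would be a supersolution for the constant $\lambda'Q(x_0)$ that vanishes at $0$ and lies above $\lambda Q(x_0)|z\cdot e|$. This contradicts (T2). ∎

## 8. Proof of Theorem A(d)

Let $Q\equiv1$, and let $u_*$ be the singular minimizing cone in $\mathbb R^7$ of [DJ]. By [ESV, Theorem 1.5], there are entire classical solutions $u^-\le u_*\le u^+$ with these properties:

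- $u^-$ vanishes near $0$, and $u^+(0)>0$;
- $\pm(u^\pm-x\cdot\nabla u^\pm)>0$ on $\overline{\Omega(u^\pm)}$;
- $u_t^\pm:=t\,u^\pm(\cdot/t)\to u_*$ locally uniformly as $t\downarrow0$.

The second property gives $u_t^-<u_*$ on $\overline{\Omega(u_t^-)}$, and $u_*<u_t^+$ on $\overline{\Omega(u_*)}$. Regard all these as functions on $\mathbb R^d$. The singular set of $u_*$ is then $\{0\}\times\mathbb R^{d-7}$. We show that $u_*$ is extremal in both senses.

Let $v$ be a supersolution that equals $u_*$ outside a compact subset of a ball $B$. Fix $t_0>0$. For large $t$, the set $\overline{\Omega(u_t^-)}$ misses $\overline B$. So there is $\delta>0$ with $(1+\delta)u_t^-<v$ on $\partial B\cap\overline{\Omega(u_t^-)}$ for all $t\ge t_0$.

Suppose that this strict inequality fails somewhere in $\overline B\cap\overline{\Omega(u_t^-)}$ for some $t\geq t_0$, and take the largest such $t$. Then $(1+\delta)u_t^-$ touches $v$ from below in $B$. Contact in the positive phase would propagate to $\partial B$ by the strong maximum principle, which is impossible. Contact on $\Gamma(u_t^-)$ violates the supersolution condition. Hence $v\ge u_{t_0}^-$, and letting $t_0\to0$ gives $v\ge u_*$.

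For a subsolution $v$, slide $(1-\delta)u_t^+$ down from large $t$ and consider the first contact in $\overline B\cap\overline{\Omega(v)}$. The same two contradictions give $v\le u_*$. ∎

## References

[AFS] F. Abedin, W. M. Feldman, K. Stinson, *Variational properties of Perron's extremal solutions in the Bernoulli one-phase problem*, arXiv:2609.14981.

[AC] H. W. Alt, L. Caffarelli, *Existence and regularity for a minimum problem with free boundary*, J. Reine Angew. Math. 325 (1981).

[AFP] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford, 2000.

[B] C. Bellettini, *Extensions of Schoen–Simon–Yau and Schoen–Simon theorems via iteration à la De Giorgi*, Invent. Math. (2025).

[C] L. Caffarelli, *A Harnack inequality approach to the regularity of free boundaries, III*, Ann. Scuola Norm. Sup. Pisa 15 (1988).

[CJK] L. Caffarelli, D. Jerison, C. Kenig, *Global energy minimizers for free boundary problems and full regularity in three dimensions*, Contemp. Math. 350 (2004).

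[CS] L. Caffarelli, S. Salsa, *A Geometric Approach to Free Boundary Problems*, AMS, 2005.

[CFFS] H. Chan, X. Fernández-Real, A. Figalli, J. Serra, *Global stable solutions to the free boundary Allen–Cahn and Bernoulli problems in 3D are one-dimensional*, 2025.

[DS] D. De Silva, *Free boundary regularity for a problem with right hand side*, Interfaces Free Bound. 13 (2011).

[DJ] D. De Silva, D. Jerison, *A singular energy minimizing free boundary*, J. Reine Angew. Math. 635 (2009).

[ESV] N. Edelen, L. Spolaor, B. Velichkov, *A strong maximum principle for minimizers of the one-phase Bernoulli problem*, Indiana Univ. Math. J. (2024).

[FR] X. Fernández-Real, *Overview and recent progress on the classical Bernoulli free boundary problem*, arXiv:2611.26636.

[FRS] X. Fernández-Real, J. Serra, *The stability conjecture for the Bernoulli problem in dimension four*, arXiv:2609.05669.

[G] E. Giusti, *Direct Methods in the Calculus of Variations*, World Scientific, 2003.

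[JK] D. Jerison, N. Kamburov, *Free boundaries subject to topological constraints*, arXiv:1902.00158.

[JS] D. Jerison, O. Savin, *Some remarks on stability of cones for the one-phase free boundary problem*, Geom. Funct. Anal. 25 (2015).

[KaW] N. Kamburov, K. Wang, *Nondegeneracy for stable solutions to the one-phase free boundary problem*, Math. Ann. (2024).

[KN] D. Kinderlehrer, L. Nirenberg, *Regularity in free boundary problems*, Ann. Scuola Norm. Sup. Pisa 4 (1977).

[KrW] D. Kriventsov, G. S. Weiss, *Rectifiability, finite Hausdorff measure, and compactness for non-minimizing Bernoulli free boundaries*, arXiv:2306.10131.

[LZ] Z. Long, J. Zhou, *Global rigidity and the Hessian energy identity for the one-phase Bernoulli problem*, arXiv:2611.22799.

[OAI] OpenAI, *The critical dimension for one-phase Bernoulli minimizers*, preprint, September 2026, github.com/openai/math.

[OE] B. Orcan-Ekmekci, *On the geometry and regularity of largest subsolutions for a free boundary problem in $\mathbb R^2$: elliptic case*, Calc. Var. Partial Differential Equations 49 (2014).

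[SS] R. Schoen, L. Simon, *Regularity of stable minimal hypersurfaces*, Comm. Pure Appl. Math. 34 (1981).

[V] B. Velichkov, *Regularity of the One-phase Free Boundaries*, Springer, 2023.

[W] G. S. Weiss, *Partial regularity for weak solutions of an elliptic free boundary problem*, Comm. Partial Differential Equations 23 (1998).
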